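\documentclass{amsart}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\e{\epsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\I{\operatorname{I}}
\def\Ric{\operatorname{Ric}}
\def\Hess{\operatorname{Hess}}
\def\tr{\operatorname{tr}}
\def\diam{\operatorname{diam}}
\numberwithin{equation}{section}

\begin{document}

\title[Pointwise pinching below $1/4$]{Pointwise Pinching below $1/4$, Ricci Flow and the Differential Sphere Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

A basic problem about the sphere theorem is to decide how much of it survives when the pinching constant drops below $1/4$. Call a Riemannian manifold {\it pointwise $\delta$-pinched} if there is a function $k\ge0$ such that the sectional curvatures $K$ at each point $p$ satisfy
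$$\delta k(p)\le K\le k(p).$$
The pinching is {\it global} if $k$ is a positive constant. Building on work of B\"ohm and Wilking \cite{BW}, Brendle and Schoen \cite{BS1} proved that a compact, strictly pointwise $1/4$-pinched manifold is diffeomorphic to a spherical space form. Ni and Wolfson \cite{NW} gave a proof through complex sectional curvature. They needed strictness at only one point, provided that $\{k>0\}$ is dense. The case $\delta=1/4$ was settled completely in \cite{BS2}. See \cite{Br,NWi} for further generalizations. All these hypotheses place the curvature in a cone preserved by Ricci flow, and all imply nonnegative isotropic curvature.

Below $1/4$ the isotropic curvature can be negative, and the known classifications assume global pinching. They are due to Berger \cite{Be2} in even dimensions, to Abresch and Meyer \cite{AM} in odd dimensions, and, up to diffeomorphism, to Petersen and Tao \cite{PT}. The argument of \cite{PT} runs Ricci flow for a time that is long on the scale of every point. Under pointwise pinching the curvature may vary by an arbitrary factor over the manifold, and such a time is not given.

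In this paper we shall show that pointwise pinching by itself controls this variation. As a result the constant in the theorem of Ni and Wolfson can be taken below $1/4$, and compactness need not be assumed.

\begin{theorem}\label{main}
For each $n\ge4$ there is $\e(n)>0$ with the following property. Let $(M^n,g_0)$ be complete, connected, not flat, and pointwise $(\frac14-\e(n))$-pinched. Then $M$ is compact and one of the following holds.

(i) The normalized Ricci flow deforms $g_0$ to a metric of constant positive curvature. In particular $M$ is diffeomorphic to a spherical space form.

(ii) $n$ is even and $M$ is diffeomorphic to a locally symmetric space covered by $\C\P^{n/2}$, $\mathbb H\P^{n/4}$ or the Cayley plane.
\end{theorem}

No continuity or positivity is required of $k$. Alternative (ii) cannot be avoided below $1/4$. The compactness assertion holds in a much wider range.

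\begin{theorem}\label{compact}
A complete, connected, pointwise $\frac1{2n-3}$-pinched manifold of dimension $n\ge4$ is flat or compact.
\end{theorem}

This is an analogue of Hamilton's three-dimensional pinching conjecture. The closest earlier result is the theorem of Deruelle, Lee, Schulze, Simon and Topping \cite{DLSST} on PIC1 pinched manifolds (see also \cite{LT}), which covers pointwise $\delta$-pinching for $\delta>1/4$. In the range of Theorem \ref{compact} we also show that Ricci flow turns pointwise pinching into global pinching, and we deduce a finiteness theorem.

The main estimate is Theorem \ref{decay}, a power decay at small scales for the scale invariant average of the scalar curvature. It rests on the Einstein tensor being divergence free and uniformly elliptic. Gao, Liu and Zhang \cite{GLZ} recently used this to show that the flat set of a nonflat pinched manifold has empty interior, and our doubling estimate is a global form of their local one. The other analytic ideas we borrow are credited where they are used.

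We do not know whether $\e(n)$ can be chosen independent of $n$. Ours comes from a compactness argument and is not explicit. Nor do we know whether Theorem \ref{compact} holds for every positive pinching constant. The value $\frac1{2n-3}$ is needed only for inequality (\ref{cordes}).

\section{\bf Pointwise pinching implies a reverse H\"older inequality}

In Sections 2--5, $(M^n,g)$ is complete, connected, not flat, and pointwise $\delta$-pinched with $\delta=\frac1{2n-3}$, $n\ge4$. Positive constants $c,C$ depend only on $n$ and on their subscripts. We write $R$ for the curvature tensor, $S$ for the scalar curvature and $|E|$ for the volume of a set $E$. Given $x\in M$, put
$$B_r=B(x,r),\qquad d=d(x,\cdot),\qquad w=\tfrac12d^2,\qquad \Theta(x,r)=r^2\fint_{B_r}S .$$
Since $K\ge0$, we have $\Hess w\le g$ in the sense of distributions. We use Bishop--Gromov comparison freely. We also use the Gaussian bounds of Li and Yau \cite{LY} for the kernel of the heat semigroup $P_t$, and smooth cutoff functions with $|\nabla\phi|^2+|\Delta\phi|\le Cr^{-2}$ at every scale $r$ \cite{CC}.

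The tensor $G=\frac12Sg-\Ric$ is divergence free. In an orthonormal frame, $G(e_1,e_1)=\sum_{2\le i<j}K_{ij}$. Hence there is $\kappa=\kappa(n)>0$ such that
\begin{equation}\label{ell}
|R|\le CS,\quad K\ge\kappa S,\quad \Ric\ge\kappa Sg,\quad \kappa Sg\le G\le(\tfrac12-\kappa)Sg .
\end{equation}
We take $\kappa$ so small that $\beta\doteqdot\frac{2(n-2)\kappa}{1-2\kappa}\le1$, and we set $\alpha=\beta/2$.

The traceless Ricci tensor satisfies a condition of Cordes type:
\begin{equation}\label{cordes}
|\Ric^\circ|\le\theta_0\frac{n-2}{2\sqrt{n(n-1)}}\,S,\qquad \theta_0^2=\frac{(1-\delta)^2}{2(n-2)\delta}=\frac{2n-4}{2n-3}<1 .
\end{equation}
To see this, diagonalize $\Ric^\circ$, with eigenvalues $\rho_i$, and let $\bar K=\frac S{n(n-1)}$. Then $\sum\rho_i^2=\sum_{i<j}(K_{ij}-\bar K)(\rho_i+\rho_j)$ and $\sum_{i<j}(\rho_i+\rho_j)^2=(n-2)\sum\rho_i^2$. By Cauchy--Schwarz, $|\Ric^\circ|^2\le(n-2)\sum_{i<j}(K_{ij}-\bar K)^2$. The variance of the numbers $K_{ij}$ is at most $(k-\bar K)(\bar K-\delta k)\le\frac{(1-\delta)^2}{4\delta}\bar K^2$, and (\ref{cordes}) follows.

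The next result is in the spirit of the estimates of Fabes and Stroock \cite{FS} for adjoint solutions of elliptic equations. The proof of (b) localizes the argument of De Lellis and Topping \cite{DT}.

\begin{proposition}\label{weight}
For every ball $B_r$:

(a) $\int_{B_{2r}}S\le C\int_{B_r}S$;

(b) $\fint_{B_r}S^2\le C\big(\fint_{B_r}S\big)^2$;

(c) for each $\e>0$, we have $S>c_\e\fint_{B_r}S$ on $B_r$ outside a set of volume at most $\e|B_r|$.
\end{proposition}

\begin{proof}
(a) Let $z=(1-d^2/9r^2)_+$ and $N\ge3$. By (\ref{ell}) and $\Hess w\le g$,
$$0=\int G\cdot\Hess z^N\ge\frac N{r^2}\int z^{N-2}S\Big(c(N-1)\frac{d^2}{r^2}-C\Big).$$
Fix $N$ so that the last factor is at least $1$ where $d\ge r$. This gives (a).

(b) Let $\phi$ be a cutoff function supported in $B_{2r}$ and equal to $1$ on $B_r$. Put $F=\phi S$, $s=\e^2r^2$ and $v=\int_0^sP_tF\,dt$, so that $\Delta v=P_sF-F$. The spectral theorem and Bochner's formula give, for the $L^2$ norms,
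$$\|\Delta v\|\le\|F\|,\qquad\|\nabla v\|\le\e r\|F\|,\qquad\|\Hess^\circ v\|^2\le\tfrac{n-1}n\|F\|^2 .$$
Write $G=aSg-\Ric^\circ$ with $a=\frac{n-2}{2n}$. Integrating the divergence of $\phi\,G(\nabla v)$ and using (\ref{cordes}), we obtain
\begin{align*}
a\int F(F-P_sF)&=-\int\phi\Ric^\circ\cdot\Hess^\circ v+\int G(\nabla\phi,\nabla v)\\
&\le a\theta_0\|F\|^2+C\e\int_{B_{2r}}S^2 .
\end{align*}
The heat kernel bound gives $\int FP_sF\le C_\e|B_r|^{-1}(\int F)^2$. Since $\theta_0<1$,
\begin{equation}\label{almost}
\fint_{B_r}S^2\le C\e\fint_{B_{2r}}S^2+C_\e\Big(\fint_{B_{2r}}S\Big)^2 .
\end{equation}
Let $Q<\infty$ be the supremum of $(\rho/r)^{2n}\fint_{B(y,\rho)}S^2$ over all balls with $d(x,y)+2\rho\le2r$. Cover such a ball by at most $C$ balls $B(z,\rho/4)$ with $z\in B(y,\rho)$. Each $B(z,\rho/2)$ is again admissible, so (\ref{almost}) yields $Q\le C\e Q+C_\e(\fint_{B_{2r}}S)^2$. Choose $\e$ small and use (a).

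(c) By (a) and (b), the set $\{S>0\}$ occupies a definite fraction of every ball. So $S>0$ almost everywhere, by the Lebesgue density theorem. By (b) and H\"older's inequality, $\fint_BS\le C(\fint_BS^{1/2})^2$ on every ball $B$. In terms of $\psi=S^{-1/2}$ and the doubling measure $\mu=S\,d\mathrm{vol}$, this reads
$$\Big(\fint_B\psi^2d\mu\Big)^{1/2}\le C\fint_B\psi\,d\mu .$$
Gehring's lemma for doubling measures \cite[Chapter 3]{BB} says that the exponent $2$ in such an inequality can be raised to some $2+2b$, with $b>0$ and the new constant depending only on $C$ and the doubling constant. (An enlargement of the ball on the right is harmless by (a).) Thus $\fint_BS^{-b}\le C(\fint_BS)^{-b}$, and (c) follows from Chebyshev's inequality.
\end{proof}

For $y\in M$ let $\gamma_y:[0,1]\to M$ be a minimal geodesic from $x$ to $y$, and set
$$D(y)=\kappa\,d(y)^2\int_0^1t^2S(\gamma_y(t))\,dt .$$
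At cut points we take the infimum over $\gamma_y$. The second variation formula, applied to $t$ times a parallel field, gives
\begin{equation}\label{hessw}
\Hess w\le g-D\,(g-\nabla d\otimes\nabla d).
\end{equation}
At cut points this holds in the support sense, with $\nabla d$ the terminal direction of $\gamma_y$.

\begin{proposition}\label{defect}
Let $r\le\diam M$. For each $\e>0$ we have $D>c_\e\Theta(x,r)$ on $B_r$ outside a set of volume at most $\e|B_r|$. Moreover $\Theta(x,r)\le C$.
\end{proposition}

\begin{proof}
There is a point $q$ with $d(q)=r/2$. The ball $B_{\e r}$ lies in an annulus of width $2\e r$ about $q$, so $|B_{\e r}|\le C\e|B_r|$. Let $E$ be the exceptional set in Proposition \ref{weight}(c). Volume comparison gives
$$\int_{B_r}\int_{1/2}^11_E(\gamma_y(t))\,dt\,dy\le2^n|E| .$$
So for $y$ outside a set of volume $C\e|B_r|$, we have $d(y)\ge\e r$ and $\gamma_y(t)\notin E$ for at least half of the $t\in[\frac12,1]$. After renaming $\e$, this is the first claim.

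By (\ref{hessw}), $(n-1)D\le n-\Delta w$ as distributions. Testing with a cutoff function gives $\fint_{B_r}D\le C$. The second claim now follows from the first with $\e=\frac12$.
\end{proof}

\section{\bf Small averaged curvature decays}

Hamilton's matrix Harnack estimate \cite{H2} requires parallel Ricci curvature. We need an integral version in which no derivative of the curvature appears. For a symmetric tensor $A$, write $A=A_+-A_-$ for its decomposition into positive and negative parts.

\begin{proposition}\label{harnack}
Let $\lambda\in\{0,1\}$, and let $f$ be a smooth solution of $\partial_tf=\Delta f-\lambda|\nabla f|^2$ on $M\times[t_1,t_2]$. Let $\tau(t)>0$ satisfy $\tau'=2\lambda$. Put $\rho=e^{-\lambda f}$ and $A=\tau\Hess f-g$. If $\iint|\Hess f|^2\rho<\infty$, then
$$\tau\int|A_+|^2\rho\,\Big|_{t=t_2}\le\tau\int|A_+|^2\rho\,\Big|_{t=t_1}+C\int_{t_1}^{t_2}\!\!\int\tau^3S^2|\nabla f|^2\big(1+\lambda\tau|\nabla f|^2\big)\rho .$$
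\end{proposition}

\begin{proof}
Let $h=\Hess f$. The Ricci identities give
\begin{align*}
\Delta h_{ij}&=\nabla_i\nabla_j\Delta f+R_{il}h_{lj}-R_{ikjl}h_{kl}+\nabla_kF_{kij},\\
\nabla_i\nabla_j|\nabla f|^2&=2(h^2)_{ij}+2f_k\nabla_kh_{ij}+2R_{ikjl}f_kf_l,
\end{align*}
where $F_{kij}=g_{ki}R_{jl}f_l+R_{kijl}f_l$, so that $|F|\le CS|\nabla f|$. With $\Box=\partial_t-\Delta+2\lambda\nabla_{\nabla f}$ we get
$$\Box A_{ij}=-\frac{2\lambda}\tau(A+A^2)_{ij}-\tau\big(R_{il}h_{lj}-R_{ikjl}h_{kl}+2\lambda R_{ikjl}f_kf_l+\nabla_kF_{kij}\big).$$
Pair this with $P=A_+$. In a common eigenbasis the eigenvalues $p_i$ of $P$ are a nondecreasing function of the eigenvalues $h_i$ of $h$. Since $K\ge0$,
$$P_{ij}(R_{il}h_{lj}-R_{ikjl}h_{kl})=\sum_{i<j}K_{ij}(p_i-p_j)(h_i-h_j)\ge0,\qquad P_{ij}R_{ikjl}f_kf_l\ge0 .$$
The function $\Phi=\frac12|A_+|^2$ is $C^{1,1}$ in $A$. Its gradient $P$ is the projection onto a convex cone, so $\langle\nabla P,\nabla A\rangle\ge|\nabla P|^2$. Therefore, weakly,
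$$(\partial_t-\Delta)(\Phi\rho)=\rho\,\Box\Phi\le\Big(-\frac{2\lambda}\tau|P|^2-|\nabla P|^2-\tau P_{ij}\nabla_kF_{kij}\Big)\rho .$$
Multiply by $\phi^2$, where $\phi$ is a cutoff function at scale $r$, and integrate the last term by parts. It contributes at most
$$\tau\int|F|\big(\phi^2|\nabla P|+2\phi|\nabla\phi||P|+\lambda\phi^2|\nabla f||P|\big)\rho .$$
Young's inequality then gives
$$\Big(\frac d{dt}+\frac{2\lambda}\tau\Big)\int|P|^2\phi^2\rho\le C\int\tau^2|F|^2(1+\lambda\tau|\nabla f|^2)\rho+\frac C{r^2}\int|P|^2\rho .$$
Multiply by $\tau$, integrate in time, and let $r\to\infty$, using $|P|\le\tau|h|$.
\end{proof}

We apply this to the heat kernel $H=e^{-f}$ with pole $x$, taking $\lambda=1$ and $\tau=2t$. We study
$$I(t)=\int SH,\qquad J(t)=tI(t),\qquad 0<t\le(\diam M)^2 .$$
Quantities like $J$ occur in Hamilton's monotonicity formulas \cite{H3} and in Ni's K\"ahler gap theorem \cite{Ni}. By Proposition \ref{weight} and the Gaussian bounds,
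\begin{equation}\label{gauss}
c\,\Theta(x,\sqrt t)\le J(t)\le C\,\Theta(x,\sqrt t),\qquad\int S^2\Big(1+\frac{d^2}t\Big)^2H\le CI(t)^2 .
\end{equation}
Kotschwar's gradient estimate \cite{Ko} gives $t|\nabla f|^2\le C(1+d^2/t)$. From the identity
$$(\partial_t-\Delta)(|\nabla f|^2H)=-2\big(|\Hess f|^2+\Ric(\nabla f,\nabla f)\big)H$$
we then get $\int_t^\infty\!\int|\Hess f|^2H\le C/t$. In particular $t_1\int|A_+|^2H\to0$ along a sequence of times $t_1\to0$. Proposition \ref{harnack} now yields
\begin{equation}\label{Aplus}
\int|A_+|^2H\le\frac Ct\int_0^t\Theta(x,\sqrt s)^2ds\le C\int_0^1\min\{1,u^{-n}J(t)^2\}\,du .
\end{equation}
In the last step we used Proposition \ref{defect} and volume comparison.

The bounds above allow us to integrate by parts, for almost every $t$, to get $\int G\cdot\Hess H=0$. Since $I'=\int S\Delta H$, this says
$$\int(\Ric-\kappa Sg)\cdot\Hess H=(\tfrac12-\kappa)I' .$$
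Now $\Ric-\kappa Sg\ge0$, and $\Hess H\ge-H\Hess f\ge-\frac H{2t}(g+A_+)$. Hence
$$(1-2\kappa)\,tI'\ge-(1-n\kappa)I-C\int S|A_+|H .$$
By (\ref{gauss}) and Cauchy--Schwarz this gives
$$\frac{tJ'}J\ge\frac\beta2-C\Big(\int|A_+|^2H\Big)^{1/2}.$$
By (\ref{Aplus}) there is $\eta_1(n)>0$ such that $tJ'\ge\frac\beta4J$ wherever $J\le\eta_1$. So if $J(t_*)<\eta_1$, then $J<\eta_1$ on all of $(0,t_*]$, and there $J(t)\le(t/t_*)^{\beta/4}J(t_*)$. In view of (\ref{gauss}) we have shown the following.

\begin{proposition}\label{small}
There is $\eta=\eta(n)>0$ such that, if $r_1\le\diam M$ and $\Theta(x,r_1)\le\eta$, then $\Theta(x,r)\le C(r/r_1)^\alpha\Theta(x,r_1)$ for all $r\le r_1$.
\end{proposition}

\section{\bf Pinched manifolds are flat or compact}

We next show that the hypothesis of Proposition \ref{small} is met at a definite scale. No lower volume bound is available, so collapsed limits have to be allowed.

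\begin{proposition}\label{scale}
There is $\theta=\theta(n)>0$ such that for every $x$ and every $r_0\le\diam M$ there is $r_1\in[\theta r_0,r_0]$ with $\Theta(x,r_1)\le\eta$.
\end{proposition}

\begin{proof}
If not, there are $(M_i,x_i)$ with $\diam M_i\ge1$ and $\Theta(x_i,\cdot)>\eta$ on $[1/i,1]$. A subsequence converges to an Alexandrov space which is not a point. Its tangent cone at the base point is a metric cone $(X,o)$ over a space of directions \cite{BGP}. After rescaling slowly and passing to a subsequence, we may assume that $(M_i,x_i)\to(X,o)$, that $\diam M_i\to\infty$, and that for each fixed $r>0$ and all large $i$
\begin{equation}\label{two}
\eta\le\Theta(x_i,r)\le C .
\end{equation}
We may also assume that the measures $\nu_i=d\mathrm{vol}/|B(x_i,1)|$ converge to a measure $\nu$. By Proposition \ref{weight}, $\int_{B_r}S^2d\nu_i\le Cr^C$ for $r\ge1$. Either $\dim X\ge2$, or $X$ is a line or a ray. In the last two cases the curvature-dimension condition passes to the limit and gives $\nu=V(r)\,dr$, with $V^{1/(n-1)}$ positive and concave in the interior of $X$ (see \cite{St,KL}).

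\medskip

{\it Case 1: $\dim X\ge2$.} Choose two points at distance $1$ from $o$ which subtend an angle in $(0,\pi)$, and fix small balls about them. Any minimal unit speed geodesic $\xi$ from one ball to the other stays in $B(o,3)$ and develops to a planar segment on a line missing the origin. So
$$(w\circ\xi)''=1,\qquad 1-((d\circ\xi)')^2\ge c_0>0 .$$
By Proposition \ref{defect}, the set $E_i=\{D\le c_\e\eta\}\cap B(x_i,3)$ has volume at most $\e|B(x_i,3)|$. The segment inequality \cite[Theorem 2.11]{CC} provides minimal geodesics $\xi_i$ between the corresponding balls in $M_i$ which spend time at most $C_0\e$ in $E_i$. Here $C_0$ is independent of $i$ and $\e$. Fix $\e$ so that this is less than a quarter of their length. By (\ref{hessw}),
$$1-(w\circ\xi_i)''\ge D(\xi_i)\big(1-((d\circ\xi_i)')^2\big)$$
as distributions. A subsequence of the $\xi_i$ converges to some $\xi$ as above, and the left side then tends to zero. By semiconcavity, $(d\circ\xi_i)'\to(d\circ\xi)'$ almost everywhere. So the integral of the right side over the middle half of $\xi_i$ stays bounded away from zero, a contradiction.

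\medskip

{\it Case 2: $X$ is a line.} Then $V$ is constant and $\nu_i(B_r)\to r$. For $r<1$, Cauchy--Schwarz gives $\limsup_i\Theta(x_i,r)\le Cr^{3/2}$. This contradicts (\ref{two}) when $r$ is small.

\medskip

{\it Case 3: $X=[0,\infty)$.} Concavity shows that $V$ is nondecreasing and that $m\doteqdot(rV)'/V$ takes values in $[1,n]$. Push the measures $S\nu_i$ and $G(\nabla d,\nabla d)\nu_i$ forward by $d$. By the $L^2$ bound, they subconverge to $\sigma\nu$ and $p\nu$, where $\sigma\in L^2_{loc}(\nu)$ and $\kappa\sigma\le p\le(\frac12-\kappa)\sigma$. We claim that, as distributions on $(0,\infty)$,
\begin{align}
(pV)'&\ge0,\label{ode1}\\
(rpV)'&\ge\big((\tfrac12-\kappa)(m-2)+(n-2)\kappa\big)\sigma V.\label{ode2}
\end{align}

Assume the claim for the moment. Where $m\ge2$, the right side of (\ref{ode2}) is at least $(m-2+\beta)pV$. By (\ref{ode1}) we also have $(rpV)'\ge pV$, and this is at least $(m-2+\beta)pV$ where $m\le2$. So the measure $(rpV)'$ dominates $(m-2+\beta)pV$ everywhere. As $(rV)'=mV$, this means that $r^{2-\beta}p$ is nondecreasing. The lower bound in (\ref{two}) shows $p\not\equiv0$. Hence $r^2\fint_{[0,r]}\sigma\,d\nu\to\infty$ as $r\to\infty$, contradicting the upper bound in (\ref{two}).

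To prove the claim, fix $0\le\chi\in C_c^\infty(0,\infty)$. For every smooth or semiconvex function $u$ on $M_i$,
\begin{equation}\label{test}
-\int\chi'(d)\,G(\nabla d,\nabla u)\,d\nu_i=\int\chi(d)\,G\cdot\Hess u\,d\nu_i .
\end{equation}
First take $u=-d(q_i,\cdot)$, where $q_i$ converges to a distant point $q$ of the ray. Then $\Hess u\ge-g/d(q_i,\cdot)$. By Toponogov's theorem, $\nabla u-\nabla d\to0$ uniformly almost everywhere on the support of $\chi(d)$. Letting $i\to\infty$ and then $q\to\infty$ gives (\ref{ode1}).

For (\ref{ode2}), choose $L$ with $\operatorname{supp}\chi\subset(0,L)$. Put $\tilde w=\min\{w,L^2/2\}$, and take $u=P_s\tilde w$ with $0<s\le1$. We need three facts about $u$.

First,
\begin{equation}\label{f1}
\int|(\Hess u-g)_+|^2d\nu_i\le C_Ls .
\end{equation}
Indeed $\Hess\tilde w\le g$. By Greene--Wu smoothing \cite{GW}, $\tilde w$ is a uniform limit of smooth, uniformly Lipschitz functions $w_j$, constant outside $B_{L+1}$, with $\Hess w_j\le(1+\frac1j)g$. Bochner's formula gives $\iint|\Hess P_tw_j|^2<\infty$. Also $|\nabla P_tw_j|\le P_t|\nabla w_j|\le C_Le^{-cd^2}$ for $t\le1$. Apply Proposition \ref{harnack} to $P_tw_j$ on $[0,s]$, with $\lambda=0$ and $\tau=(1+\frac1j)^{-1}$, and let $j\to\infty$.

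Second,
\begin{equation}\label{f2}
\int|\nabla(u-\tilde w)|^2d\nu_i\le C_L\sqrt s .
\end{equation}
Indeed the signed measure $\omega_i=(\Delta\tilde w)\nu_i$ is supported in $\overline B_L$, has total mass zero, and is at most $n\nu_i$. So its total variation is at most $C_L$, and the same holds for $(\Delta u)\nu_i$. Now integrate by parts and use $|u-\tilde w|\le C_L\sqrt s$.

Third, fix a sequence of values $s\to0$. After passing to a subsequence in $i$, for each of these $s$ we have $\Delta u-m_s(d)\to0$ uniformly on the support of $\chi(d)$. Here the functions $m_s$ are continuous, and $m_s\to m$ boundedly almost everywhere on $\operatorname{supp}\chi$ as $s\to0$. To see this, note that for $\psi\in C^1_c[0,L)$,
$$\int\psi(d)\,d\omega_i=-\int\psi'(d)\,d\;d\nu_i\longrightarrow-\int\psi'\,rV\,dr=\int\psi m\,d\nu .$$
So the $\omega_i$ subconverge to a finite measure $\omega$ which equals $m\nu$ on $[0,L)$. For fixed $s$, the heat kernels of $M_i$ relative to $\nu_i$ are locally bounded and equicontinuous. They subconverge to a kernel $H_s$ on $X$ which obeys the Gaussian upper bound and has $\int H_s(r,\cdot)\,d\nu=1$. Since $\Delta u=P_s\Delta\tilde w$, we may take $m_s(r)=\int H_s(r,\cdot)\,d\omega$. These functions are uniformly bounded on $\operatorname{supp}\chi$ and converge to $m$ at its points of continuity.

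Now let $A=\Hess u-g$, so that $\tr A_-=n-\Delta u+\tr A_+$. By (\ref{ell}),
$$G\cdot\Hess u\ge\tr G-G\cdot A_-\ge S\Big(\frac{n-2}2-\big(\tfrac12-\kappa\big)(n-\Delta u)\Big)-CS|A_+| .$$
Insert this in (\ref{test}). By (\ref{f1}), (\ref{f2}) and the $L^2$ bound for $S$, we may drop the term $S|A_+|$ and replace $\nabla u$ by $\nabla w=d\,\nabla d$ on the left. The error is $O(s^{1/4})$, uniformly in $i$. Letting $i\to\infty$ and then $s\to0$ gives
$$-\int\chi'\,rpV\,dr\ge\int\chi\Big(\frac{n-2}2-\big(\tfrac12-\kappa\big)(n-m)\Big)\sigma V\,dr,$$
which is (\ref{ode2}).
\end{proof}

Apply Proposition \ref{small} below the scale $r_1$ of Proposition \ref{scale}, and volume comparison between $r_1$ and $r_0$. Together with Proposition \ref{defect}, this gives the main estimate.

\begin{theorem}\label{decay}
For all $x\in M$ and $0<r\le r_0\le\diam M$,
$$\Theta(x,r)\le C\Big(\frac r{r_0}\Big)^\alpha\Theta(x,r_0)\le C\Big(\frac r{r_0}\Big)^\alpha .$$
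\end{theorem}

If $M$ were noncompact, we could let $r_0\to\infty$ and conclude that $S\equiv0$, so that $M$ would be flat. This proves Theorem \ref{compact}.

\section{\bf Ricci flow turns pointwise pinching into global pinching}

Let $\mathcal C$ be the cone of curvature operators with nonnegative complex sectional curvature, and let $\I$ be the curvature operator of the unit sphere. In a moving frame Ricci flow satisfies $(D_t-\Delta)R=Q(R)$, with $Q$ quadratic. The equation $R'=Q(R)$ preserves $\mathcal C$ (\cite{BS1}, \cite[Section 2]{NW}).

The comparison below with $u\I$, for a solution $u$ of the heat equation, follows \cite[Proposition 4.1]{NW}. For related smoothing results under almost nonnegative or integrally small curvature, see \cite{BCW,CL}.

\begin{theorem}\label{flow}
There are $T>0$ and positive continuous functions $c(t),C(t)$ on $(0,T]$, depending only on $n$, with the following property. Let $(M,g_0)$ be as in Section 2, scaled to have diameter $1$. Then the Ricci flow from $g_0$ exists on $[0,T]$, and for $0<t\le T$:

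(a) $c(t)\le K_{g(t)}\le C(t)$ on all of $M$;

(b) if $0\le\e\le1$ and $R+\e S\I\in\mathcal C$ at time $0$, then $R+\e C(t)\I\in\mathcal C$ at time $t$.
\end{theorem}

\begin{proof}
Let $S_0$ be the initial scalar curvature and $\bar S$ its mean. Then $\bar S=\Theta(x,1)\le C$. Let $u$ solve $\partial_tu=\Delta_{g(t)}u$ with $u(\cdot,0)=S_0$, and put $\Lambda(t)=\max_M|R|$. We first consider times $t\le1$ for which $\int_0^t\Lambda\le1$. For such times $g(t)$ is uniformly equivalent to $g_0$. Also $(\partial_t-\Delta)|R|\le C\Lambda|R|$, and so $|R|\le Cu$.

Fix $x$ and $t$, and let $\phi=e^{-d/\sqrt t}$, with $d$ measured in $g_0$. For $s\le t$,
$$\frac d{ds}\int u^2\phi^2\,d\mathrm{vol}_{g(s)}\le C\Big(\frac1t+\Lambda(s)\Big)\int u^2\phi^2\,d\mathrm{vol}_{g(s)} .$$
By Proposition \ref{weight} and Theorem \ref{decay}, it follows that
$$\int u(\cdot,t)^2\phi^2\le C\int S_0^2\phi^2\le C|B_{\sqrt t}|\big(\bar S\,t^{\alpha/2-1}\big)^2 .$$
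So for each $\rho\in(0,1)$ there is $y\in B_{\rho\sqrt t}$ with $u(y,t)\le C_\rho\bar S\,t^{\alpha/2-1}$. Under Ricci flow, $u^2+2(s-\frac t2)|\nabla u|^2$ is a subsolution of the heat equation for $s\in[\frac t2,t]$. Therefore $\sqrt t\,|\nabla u|(\cdot,t)\le\max u(\cdot,\frac t2)$. Thus $U(t)=t^{1-\alpha/2}\max u(\cdot,t)$, which is bounded near $t=0$, satisfies
$$U(t)\le C_\rho\bar S+C\rho\,U(t/2).$$
Taking $\rho$ small, we obtain
\begin{equation}\label{upper}
|R|\le Cu\le C\bar S\,t^{\alpha/2-1},\qquad\int_0^t\Lambda\le Ct^{\alpha/2}.
\end{equation}
By continuity, the flow exists and satisfies (\ref{upper}) up to a time $T(n)$. We shall decrease $T$ twice more.

Put $\zeta(t)=\kappa-C_1\int_0^t\Lambda$. Since $|Q(R)|\le C\Lambda u$, the tensor
$$(D_t-\Delta)(R-\zeta u\I)=Q(R)+C_1\Lambda u\I$$
is a nonnegative curvature operator when $C_1=C_1(n)$ is large. Hamilton's maximum principle \cite{H1} shows that $R-\zeta u\I$ keeps nonnegative sectional curvature. For $T$ small we conclude that
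\begin{equation}\label{Ku}
\tfrac\kappa2u\le K\le Cu .
\end{equation}

Next we bound $u$ from below. From $\frac d{dt}\int u=-\int Su$ we get $\max u(\cdot,t)\ge c\bar S$. Let $u^*=\max u(\cdot,\frac t2)$, which is at most $C\bar S\,t^{\alpha/2-1}$. Zhang's gradient estimate for the heat equation under Ricci flow \cite{Z} gives $|\nabla\log u|^2\le\frac2t\log\frac{u^*}u$ at time $t$. So $\sqrt{\log(u^*/u)}$ has Lipschitz constant at most $t^{-1/2}$. As the diameter is at most $C$, we get $u\ge c(t)\bar S$ everywhere.

By Gromov's theorem \cite{Gr}, a compact manifold with $\max|K|\cdot\diam^2$ below a dimensional constant is covered by $\R^n$. This is impossible for $g(T)$, which has positive curvature. Hence $\bar S\ge c$ by (\ref{upper}), and (a) follows.

For (b), let $\ell=\e u\exp(C_2\int_0^t\Lambda)$ and $\widetilde R=R+\ell\I$. As long as $C_2\int_0^t\Lambda\le1$, we have $\ell\le C\Lambda$ by (\ref{Ku}). Then $|Q(\widetilde R)-Q(R)|\le C\Lambda\ell$, with $C$ independent of $C_2$. Choose $C_2$ large and then $T$ small. Then
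$$(D_t-\Delta)\widetilde R-Q(\widetilde R)=Q(R)-Q(\widetilde R)+C_2\Lambda\ell\I$$
is a nonnegative curvature operator, and so lies in $\mathcal C$. The maximum principle gives $\widetilde R\in\mathcal C$, and (b) follows from (\ref{upper}).
\end{proof}

A compact manifold with $c\le K\le C$ has injectivity radius bounded below in terms of $n,c,C$ in two situations. One is when $n$ is even, by the theorems of Klingenberg and Synge. The other is when it is simply connected with finite $\pi_2$, by Petrunin--Tuschmann \cite{PTu} and Fang--Rong \cite{FR}. Cheeger's finiteness theorem, applied to $g(T)$, therefore gives the following.

\begin{corollary}
In each even dimension $n\ge4$, the complete, connected, nonflat, pointwise $\frac1{2n-3}$-pinched manifolds have finitely many diffeomorphism types. In odd dimensions the same holds for those which are simply connected with finite $\pi_2$.
\end{corollary}

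\section{\bf Almost $1/4$-pinched manifolds}

We shall use the following result of Brendle and Schoen \cite[Section 4]{BS2}. Their hypothesis, that $N\times\R^2$ has nonnegative isotropic curvature, is equivalent to $R\in\mathcal C$ by \cite[Proposition 5.1]{NW}.

\begin{theorem}[Brendle--Schoen]\label{bs}
Let $N^n$, $n\ge4$, be compact and locally irreducible, with $R\in\mathcal C$. Then the normalized Ricci flow converges to a metric of constant curvature, or the universal cover of $N$ is K\"ahler and biholomorphic to $\C\P^{n/2}$, or the universal cover is a compact symmetric space.
\end{theorem}

The final compactness argument follows the scheme of Petersen and Tao \cite{PT}, with Theorem \ref{flow} in place of their global curvature bounds.

\begin{proof}[Proof of Theorem \ref{main}]
We take $\e(n)\le\frac1{20}$. Then $\frac14-\e(n)\ge\frac15\ge\frac1{2n-3}$, and $M$ is compact by Theorem \ref{compact}. Suppose there are nonflat, pointwise $(\frac14-\e_i)$-pinched manifolds $(M_i,g_i)$, with $\e_i\to0$, which satisfy neither (i) nor (ii). Scale them to have diameter $1$.

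The tensor $R+\frac43\e_ik\I$ is pointwise $1/4$-pinched, so it lies in $\mathcal C$ by \cite[Proposition 3.2]{NW}. Since $\frac43k\le S$, also $R+\e_iS\I\in\mathcal C$. By Theorem \ref{flow}, the Ricci flows $g_i(t)$ satisfy
\begin{equation}\label{final}
c\le K\le C,\qquad R+C\e_i\I\in\mathcal C\qquad\text{for }t\in[T/4,T].
\end{equation}

Let $N_i=M_i$ if $n$ is even. If $n$ is odd, let $N_i$ be the universal cover of $M_i$, which is compact by (\ref{final}). In the odd case $b_2(N_i)=0$ for large $i$, by the following argument of Berger \cite{Be1}. On a pointwise $\delta$-pinched manifold, $|R_{1234}|\le\frac23(1-\delta)k$ in every orthonormal frame. So the curvature term in Bochner's formula for a two-form $\sum_a\lambda_ae_{2a-1}\wedge e_{2a}$ is at least
$$\big(2(n-2)\delta-\tfrac23(n-3)(1-\delta)\big)\,k\sum_a\lambda_a^2 .$$
The first factor equals $\frac12$ at $\delta=\frac14$, so it is positive for $\delta$ near $\frac14$. A harmonic two-form for the lift of $g_i$ is then parallel and vanishes where $k>0$, hence is zero. Thus $\pi_2(N_i)=H_2(N_i;\mathbb Z)$ is finite.

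In both cases the estimates recalled in Section 5 bound the injectivity radius of $(N_i,g_i(T/2))$ from below, and Myers' theorem bounds its diameter. By Shi's estimates and Hamilton's compactness theorem \cite{H4}, a subsequence of these metrics converges smoothly to a compact manifold $(N,h)$, and $N$ is diffeomorphic to $N_i$ for large $i$. By (\ref{final}), $h$ has $K>0$ and $R\in\mathcal C$. In particular it is locally irreducible, and Theorem \ref{bs} applies.

Suppose the normalized flow from $h$ converges to constant curvature. Then the flow from $h$ is strictly $1/4$-pinched at some finite time. By continuous dependence on the initial metric, the same is true of the flow on $N_i$, and hence on $M_i$, for large $i$. By \cite{BS1}, $M_i$ satisfies (i), a contradiction.

Otherwise the universal cover of $N$ is either a symmetric space of rank one other than the sphere, or K\"ahler and biholomorphic to $\C\P^{n/2}$. So $n$ is even and $M_i$ is diffeomorphic to $N$. In the symmetric case $M_i$ satisfies (ii).

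In the K\"ahler case, Synge's theorem shows that $N$ is $\C\P^{n/2}$ or its quotient by a free isometric involution $\iota$. Since $b_2(\C\P^{n/2})=1$, the map $\iota$ preserves the K\"ahler form up to sign. Holomorphic automorphisms of $\C\P^{n/2}$ have fixed points, so $\iota$ is antiholomorphic. It is therefore induced by an antilinear map of $\C^{n/2+1}$ whose square, after scaling, is $\pm1$. The sign is negative because $\iota$ is free. Thus $\iota$ comes from a quaternionic structure. It is linearly conjugate to the standard one, which is an isometry of the Fubini--Study metric. Again $M_i$ satisfies (ii), and this contradiction completes the proof.
\end{proof}

\end{document}
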